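\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{example}[thm]{Example}

\newcommand{\G}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\ex}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\bfd}{\mathbf d}
\newcommand{\eps}{\epsilon}
\newcommand{\fx}{\mathfrak x}
\newcommand{\fy}{\mathfrak y}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}

\title{Symmetry and canonical labelling of random graphs\\ with arbitrary degree sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm that computes a canonical labelling and the automorphism group of any graph. For every degree sequence, its expected running time on a uniformly random graph with those degrees is bounded by one fixed polynomial. The same holds for a uniformly random member of any fractional isomorphism class. The proof rests on a structure theorem for the symmetries of these random graphs, which needs no assumption on the degrees. We also show that no Weisfeiler--Leman algorithm of bounded dimension works in this generality.
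\end{abstract}

\section{Introduction}

Erd\H{o}s and R\'enyi~\cite{ER} proved that almost every graph is asymmetric. Babai, Erd\H{o}s and Selkow~\cite{BES} made this effective by finding a fast \emph{canonical labelling} for almost every graph. This is a rule for numbering the vertices under which isomorphic graphs become identical, so it solves the graph isomorphism problem. No polynomial-time rule is known for all graphs. It is therefore natural to ask how much of a graph can be prescribed before the symmetries of a typical instance become hard to find.

The most studied prescription is the degree sequence. Let $\G(\bfd)$ be a uniformly random simple graph on $[n]$ with degree sequence $\bfd$. Random $d$-regular graphs are asymptotically almost surely (a.a.s.) asymmetric for $3\le d\le n-4$, by work of Bollob\'as~\cite{Bol82}, McKay and Wormald~\cite{MW}, and Kim, Sudakov and Vu~\cite{KSV}. Brick, Gao and Southwell~\cite{BGS} located the threshold of symmetry for bounded degree sequences, and obtained partial results when the maximum degree grows slowly. On the algorithmic side, graphs of bounded degree can be canonically labelled in polynomial time~\cite{Luks,BL}. For random regular graphs of all degrees, an algorithm that a.a.s.\ succeeds in polynomial time was found only recently, by Isaev, Makai, McKay, Pra{\l}at, Tan and Zhukovskii~\cite{IMMPTZ}.

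In this paper we treat all degree sequences, including those for which $\G(\bfd)$ has a large automorphism group. Throughout, $n\ge2$.

\begin{thm}\label{thm:degrees}
There are a deterministic algorithm and a constant $C$ with the following properties. Given any graph $G$, the algorithm outputs a canonical labelling of $G$ and generators of $\Aut(G)$. For every graphical sequence $\bfd=(d_1,\dots,d_n)$, its expected running time on $\G(\bfd)$ is at most $n^C$.
\end{thm}

Much more than the degrees may be prescribed. \emph{Colour refinement} sorts the vertices by degree, then by their numbers of neighbours in each of the resulting classes, and so on. It stops at an ordered partition $(V_1,\dots,V_k)$ in which every vertex of $V_i$ has the same number $d_{ij}$ of neighbours in $V_j$. We call the sets $V_i$ the \emph{cells} of $G$, and $\tau=((V_i),(d_{ij}))$ the \emph{type} of $G$. Two graphs have the same type up to relabelling exactly when they are fractionally isomorphic~\cite{RSU}. Let $\G(\tau)$ be a uniformly random graph of type $\tau$.

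\begin{thm}\label{thm:types}
There are a deterministic algorithm, computing a canonical labelling and generators of the automorphism group of any graph, and a constant $C$, such that the expected running time on $\G(\tau)$ is at most $n^C$ for every type $\tau$ on $[n]$.
\end{thm}

Behind this is a description of the possible symmetries. The \emph{blocks} of $G$ are the graphs $G[V_i]$ and the bipartite graphs $G[V_i,V_j]$. The \emph{reduced graph} $H$ is obtained by complementing every block of density greater than $1/2$. We use the cells of $G$ to define the blocks of $H$. The automorphisms of $G$ are precisely the automorphisms of $H$ that preserve every cell.

\begin{thm}\label{thm:structure}
There are constants $D,t,C$ such that every type $\tau$ on $[n]$ has a union $S$ of cells with the following properties.
\begin{enumerate}
\item[(a)] For every graph of type $\tau$, the graph $H-S$ is a forest.
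\item[(b)] For every $m\ge1$, with probability at least $1-n^Ce^{-m}$, each cell $U\subseteq S$ of $G=\G(\tau)$ satisfies one of the following:
\begin{itemize}
\item the pointwise stabiliser in $\Aut(G)$ of some set of at most $t$ vertices has only orbits of size at most $m$ on $U$;
\item $U$ lies in a union of blocks of $H$ that has maximum degree at most $2D$ and at most $m$ components.
\end{itemize}
\end{enumerate}
\end{thm}

\noindent\emph{Remark.}
(a) Theorem~\ref{thm:types} applies to every random graph in which graphs of the same type are equally likely. Examples are $\G(n,p)$ for every $p$, and uniformly random graphs with a specified joint degree matrix.

(b) The proof also shows that $\G(\tau)$ can be tested for isomorphism with any other graph in expected polynomial time, even if the other graph is chosen after seeing $\G(\tau)$.

(c) The exponent $C$ is large and we do not compute it. The specialised algorithms cited here are much faster where they apply. Also, our results decide whether each outcome is symmetric, but give no formula in $\bfd$ for the probability of symmetry.
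\medskip

The known algorithms for $\G(n,p)$ and for random regular graphs of large degree are based on refinement procedures. For general degree sequences these do not suffice. The following example is verified in the Appendix.

\begin{example}\label{ex:WL}
There are $c>0$ and, for infinitely many $n$, a sequence $\bfd$ of length $n$ with the following property. A.a.s.\ the Weisfeiler--Leman algorithm of dimension $\lfloor c\log n/\log\log n\rfloor$ fails to distinguish $\G(\bfd)$ from some non-isomorphic graph.
\end{example}

\noindent\emph{Proof of Theorem~\ref{thm:degrees}.} The type of a graph determines the degree of each vertex. Hence $\G(\bfd)$, conditioned on having type $\tau$, is distributed as $\G(\tau)$. Apply Theorem~\ref{thm:types} and average over $\tau$.\qed
\medskip

\noindent\textbf{Other related work.}
In the worst case, Babai~\cite{Babai} computes canonical labellings in quasipolynomial time, and a recent preprint~\cite{HJ} announces an $n^{O(\log n)}$ isomorphism test. Babai and Ku\v{c}era~\cite{BK} label $\G(n,1/2)$ in linear expected time. After work of Linial and Mosheiff~\cite{LM} and others, algorithms that a.a.s.\ label $\G(n,p)$ in polynomial time for every $p$ were obtained by Anastos, Kwan and Moore~\cite{AKM} and by Verbitsky and Zhukovskii~\cite{VZ}. The paper~\cite{AKM} also treats random perturbations of an arbitrary graph, a model that our results do not cover.

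We use several ideas from earlier work. Complementing blocks and looking for a forest comes from the characterisation of the graphs identified by colour refinement~\cite{AKRV,KSS}; see also the disparity graph of~\cite{AKM}. For regular graphs, our Lemma~\ref{lem:heavy} is a relative of the main theorem of~\cite{IMMPTZ}, whose proof also first breaks up large classes and then uses anticoncentration. Their theorem gives a discrete partition a.a.s. We need less from the partition, but we need exponential tails, and we must handle arbitrarily unbalanced bipartite graphs. Resampling the private neighbours of two vertices is a known device, used for instance by Cook~\cite{Cook}. Section~\ref{sec:algorithm} builds on Luks~\cite{Luks}, Babai and Luks~\cite{BL}, and especially Schweitzer and Wiebking~\cite{SW}.

\section{Preliminaries and notation}

In a multigraph, $N(v)$ is the set of neighbours of $v$, and $\deg(v,Y)$ is the number of edges from $v$ to $Y$. Put $e(X,Y)=\sum_{v\in X}\deg(v,Y)$. If $\deg(v,Y)$ is the same for all $v\in X$, we denote it by $d(X,Y)$. A partition of the vertices is \emph{equitable} if $d(X,Y)$ is defined for all classes $X,Y$.

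Given an ordered partition, colour refinement repeatedly splits each class by the vector of degrees into the current classes, and orders the pieces lexicographically. In polynomial time it finds the coarsest equitable refinement, with its classes in an isomorphism-invariant order.

\begin{lemma}\label{lem:independent}
The blocks of $\G(\tau)$ are independent, and each is a uniformly random regular or biregular graph with the degrees given by $\tau$. The same holds for the blocks of the reduced graph, with the complemented degrees where appropriate.
\end{lemma}

\begin{proof}
Let $G$ have type $\tau$, and let $G'$ be any graph with $d(V_i,V_j)=d_{ij}$ for all $i,j$. Every class that arises when $G$ is refined is a union of cells. By induction, each round therefore produces the same ordered partition in $G'$ as in $G$. So $G'$ has type $\tau$, and the lemma follows.
\end{proof}

We will use the \emph{pairing} representation of a multigraph. Each vertex has as many \emph{points} as its degree, and each edge is a pair of points. A uniformly random simple graph with given degrees arises from a uniformly random pairing conditioned to be simple.

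Permutation groups are given by generators. Membership, orbits, point stabilisers, primitive quotient actions and their kernels, and lexicographically least elements of cosets can be computed in polynomial time. A subgroup with a polynomial-time membership test can be computed, together with its cosets, in time polynomial in the degree and the index. See~\cite{Seress}.

The proofs go as follows. In Section~\ref{sec:structure} we show that cycles in $H$ can arise from only four configurations of blocks. By Lemma~\ref{lem:independent}, each of them is a standard random object, and we prove that it severely restricts the symmetries of one cell. These cells form $S$. In Section~\ref{sec:algorithm} we turn the restrictions into a coset of labellings of $S$ under which each initial segment of labels has few preimages. Dynamic programming inside this coset then labels the whole graph.

\section{Structure: proof of Theorem~\ref{thm:structure}}\label{sec:structure}

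We consider a random multigraph $F$ with a set $U$ of \emph{rows} of degree $b$ and a set $W$ of \emph{columns} of degree $a$, where $2\le a\le b$. Put
\[
s=|U|\le|W|,\qquad M=bs=a|W|,\qquad p=a/s=b/|W|.
\]
There are three models.
\begin{enumerate}
\item[(I)] $U=W$, $a=b\le(s-1)/2$, and $F$ is a uniformly random simple $b$-regular graph.
\item[(II)] $U\cap W=\emptyset$, $p\le1/2$, and $F$ is a uniformly random simple bipartite graph with these degrees.
\item[(III)] $U\cap W=\emptyset$, and $F$ is given by a uniformly random bijection between the $M$ points of $U$ and the $M$ points of $W$. Multiple edges are allowed, and $p$ is unrestricted.
\end{enumerate}
For a set $I$ of vertices, let $\cP_I$ be the coarsest equitable partition of $F$ in which $U$ and $W$ are unions of classes and each vertex of $I$ is a singleton class. Define
\[
\mu_t(F)=\min_{|I|\le t}\ \max\{|X|:\ X\in\cP_I,\ X\subseteq U\}.
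\]
The next lemma is our main probabilistic estimate. It is proved in Section~\ref{sec:heavy}.

\begin{lemma}\label{lem:heavy}
For every $K\ge1$ there are $D\ge3$, $t$ and $C$ such that $\ex e^{K\mu_t(F)}\le M^C$ in all three models whenever $b\ge D$.
\end{lemma}

For bounded degrees it is enough to count components.

\begin{lemma}\label{lem:light}
For all $K,D\ge1$ there is $C$ such that the number $\mu$ of components of $F$ satisfies $\ex e^{K\mu}\le M^C$ in all three models whenever $b<D$. The same bound holds for the number of cycles of a uniformly random permutation of $M\ge2$ elements.
\end{lemma}

\begin{proof}
For $b<D$, a random pairing is simple with probability bounded below in terms of $D$, provided a simple graph exists~\cite{BBK,Bol80}. So we may use the unconditioned pairing. Expose it one pair at a time, finishing each component before starting another. All degrees are at least two. Hence a step finishes a component only if that component has exactly two unpaired points and they are paired with each other. With $j$ pairs left to expose, this has conditional probability at most $1/j$. Thus
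\[
\ex e^{K\mu}\le\prod_{j\le M}(1+e^K/j)\le(eM)^{e^K}.
\]
The same exposure works for a permutation.
\end{proof}

Fix $K\ge1$, and take $D$ and $t$ from Lemma~\ref{lem:heavy}. We construct $S$ by marking cells, starting with none marked. All blocks below are blocks of $H$.

An \emph{exit} of an unmarked cell $V$ is a block of one of two kinds. It is either a perfect matching inside $V$, or a disjoint union of stars, each with at least two leaves, whose leaves form $V$ and whose centres form another unmarked cell. In both cases it partitions $V$ into parts of equal size at least two. Apply the following rules as long as possible.
\begin{enumerate}
\item[(R1)] If an unmarked cell $U$ induces a graph $F$ of degree at least two, mark $U$.
\item[(R2)] If unmarked cells $U\ne W$, with $|U|\le|W|$, are joined by a block $F$ with both degrees at least two, mark $U$.
\item[(R3)] If three or more unmarked cells are joined in a cycle by perfect matchings, mark one of them.
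\item[(R4)] Suppose that two distinct exits belong to cells $V,V'$ that are joined by a path of perfect matchings through unmarked cells. We allow $V=V'$ and the trivial path. Identify $V$ with $V'$ along the path, so that the exits give two partitions of $V$, with parts of sizes $b\ge a\ge2$. Let $F$ have the parts of the first as rows and those of the second as columns, with one edge for each element of $V$. If $b\ge3$, the rows correspond to centres of stars; mark the cell of these centres. If $b=2$, mark $V$.
\end{enumerate}
We make all choices by a fixed polynomial-time rule that looks only at the numbers $|V_i|$ and $d_{ij}$. Let $S$ be the union of the marked cells. It depends only on $\tau$.

By Lemma~\ref{lem:independent}, the multigraphs $F$ in (R1), (R2) and (R4) follow models (I), (II) and (III) respectively, up to the names of their vertices. In (R3), the composition of the matchings is a uniformly random permutation.

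Call a marked cell $U$ \emph{heavy} if its rule produced a multigraph $F$ with $b\ge D$. Then $U$ is the row set of $F$, and we put $\mu_U=\mu_t(F)$. Call the other marked cells \emph{light}. For a light cell $U$, let $B_U$ be the union of the blocks used by its rule, and let $\mu_U$ be the number of components of $B_U$. This graph contains $U$ and has maximum degree at most $2D$. In (R4) it has no more components than $F$.

Let $\mu(G)$ be the largest $\mu_U$, or $0$ if no cell is marked. There are at most $n$ marked cells, and always $M\le n^2$. So Lemmas~\ref{lem:heavy} and~\ref{lem:light} give
\begin{equation}\label{eq:moment}
\ex\, e^{K\mu(\G(\tau))}\le 1+\sum_U\ex e^{K\mu_U}\le n^{C},
\end{equation}
where $C$ depends only on $K$.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Since (R1) and (R2) no longer apply, every nonempty block on the unmarked cells is an exit or a perfect matching between two cells. Group the unmarked cells into \emph{clusters}, connected by these perfect matchings. The cells of a cluster have equal size. By (R3), the perfect matchings between the cells of a cluster form disjoint trees, each with one vertex in every cell of the cluster. By (R4), a cluster has at most one exit.

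Suppose that $H-S$ contains a cycle. Among the clusters it meets, take one with the largest cells, and take one of its trees $T$ that the cycle meets. The cycle must use at least two edge-ends at $T$ that belong to edges not in $T$. None of these edges leads to a larger cell, so they all belong to the exit of the cluster. But that exit has exactly one edge-end at $T$. This contradiction proves (a).

For (b), take $K=1$. By~\eqref{eq:moment}, we have $\mu(G)\le m$ with probability at least $1-n^Ce^{-m}$. Light cells then satisfy the second alternative. For a heavy cell, $\Aut(G)$ acts on its multigraph $F$. Let $I$ attain $\mu_t(F)$. Each vertex of $F$ is a vertex of $G$ or an edge of a matching, so we can fix $I$ pointwise by fixing at most $t$ vertices of $G$. The stabiliser then preserves each class of $\cP_I$, which gives the first alternative.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:heavy}}\label{sec:heavy}

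We first prove two probability bounds. From them we derive four properties that hold with very high probability, and we then show deterministically that these properties force $\mu_t(F)$ to be small.

\begin{lemma}\label{lem:pairs}
Let $C_0=20e^2$. In each model, any $k\le M/8$ given pairs of points are all present with probability at most $(C_0/M)^k$.
\end{lemma}

\begin{proof}
This is immediate in model (III), so consider (I) and (II).

Suppose that $p\ge1/20$, and condition on $F$. At a vertex of degree $d$, any $h$ specified edges receive specified points with probability $1/(d(d-1)\cdots(d-h+1))\le(e/d)^h$. This gives the bound $(e^2/(ab))^k$, and $ab=pM$.

Suppose that $p<1/20$. Condition on the presence of some of the given pairs. Let $\alpha\beta$ be the next one, with $\alpha$ in row $u$ and $\beta$ in column $w$. In a pairing containing $\alpha\beta$, there are $M$ ways to choose an ordered pair $\alpha'\beta'$ of the pairing with $\alpha'$ in a row $u'$ and $\beta'$ in a column $w'$. Exclude the conditioned pairs, and those with $w'\in N(u)\cup\{u\}$ or $u'\in N(w)\cup\{w\}$. This excludes at most $2k+4ab\le M/2$ choices. For each other choice, replacing the two pairs by $\alpha\beta'$ and $\alpha'\beta$ gives a simple pairing that contains the conditioned pairs. The result determines both the original pairing and the choice. So the conditional probability of $\alpha\beta$ is at most $2/M$.
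\end{proof}

The second bound says that a class is unlikely to send many edges to several different places. Let $r=2$ or $r\ge20$, and put $\theta=1/10$ or $\theta=3/4$ respectively. A set $X$ of rows or of columns is \emph{$(r,L)$-scattered for $I$} if $X\in\cP_I$ and there are disjoint unions $Y_1,\dots,Y_r$ of classes of $\cP_I$ such that
\begin{itemize}
\item $d(X,Y_j)\ge L$ for all $j$, and
\item in models (I) and (II), $\deg(y,X)\le\theta|X|$ for all $y\in\bigcup_jY_j$.
\end{itemize}

\begin{lemma}\label{lem:scatter}
There is an absolute constant $c\in(0,1)$ such that, for fixed $I$ and $X$ with $|X|\ge1/c$, and for $L\ge1/c$, the set $X$ is $(r,L)$-scattered for $I$ with probability at most $L^{-cr|X|}$.
\end{lemma}

\begin{proof}
When $X$ is scattered, choose $Y_1,\dots,Y_r$ by a fixed rule from $\cP_I$ and the degrees between its classes. Let $h=\lfloor|X|/200\rfloor$. Independently of $F$, choose $h$ disjoint ordered \emph{couples} $(u,v)$ of vertices of $X$ uniformly at random, and let $T$ be their union. In models (I) and (II), put
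\[
A_u=N(u)\setminus(N(v)\cup T),\qquad A_v=N(v)\setminus(N(u)\cup T).
\]
In model (III), let $A_u$ and $A_v$ be the sets of points paired with points of $u$ and $v$. Call $j$ \emph{live} for $(u,v)$ if both $A_u$ and $A_v$ have at least $\ell=L/100$ elements in $Y_j$. Let $f(u,v)$ be the number of live indices, and let $\Phi=\sum\lfloor f(u,v)/2\rfloor$, summed over the couples.

First fix an outcome $F$ in which $X$ is scattered. We claim that each $j$ is live for each couple with probability at least $0.9-\theta$. In model (III) it is always live. Otherwise, let $\beta=d(X,Y_j)$. The sets $Y_j\cap N(u)\setminus N(v)$ and $Y_j\cap N(v)\setminus N(u)$ have the same size $\xi\le\beta$. A given neighbour of $u$ in $Y_j$ is adjacent to $v$ with probability at most $\theta$. So $\ex\xi\ge(1-\theta)\beta$, and hence $\pr(\xi\ge\beta/20)\ge0.95-\theta$. Given $(u,v)$, any other vertex lies in $T$ with probability at most $1/100$. By Markov's inequality, with probability at least $0.96$ both sets have at least $(\xi-1)/2$ elements outside $T$. Since $L$ is large, the claim follows.

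For both ranges of $r$ we obtain $\ex\lfloor f/2\rfloor\ge((0.9-\theta)r-1)/2\ge r/20$. As $\Phi\le hr/2$, we have $\Phi\ge hr/40$ with probability at least $1/20$. Therefore
\begin{equation}\label{eq:couples}
\pr(X\text{ is scattered})\le20\,\pr(X\text{ is scattered and }\Phi\ge hr/40).
\end{equation}

Now fix the couples. Condition on the sets $A_u\cup A_v$, and on all edges other than those joining a couple to its set $A_u\cup A_v$. The sets $A_u$ are then independent uniformly random subsets of the sets $A_u\cup A_v$, of known sizes. The conditioning determines $F-X$, and it determines $\deg(y,X)$ for every $y\notin X$.

These data determine $\cP_I$ whenever $X\in\cP_I$. Indeed, let $\mathcal Q$ be the coarsest equitable partition of $F-X$ that respects $U$ and $W$, has the vertices of $I$ as singletons, and has $\deg(\cdot,X)$ constant on each class. Then $\cP_I\setminus\{X\}$ refines $\mathcal Q$. It follows that $\mathcal Q\cup\{X\}$ is equitable in $F$, so it equals $\cP_I$. The degrees between classes are determined too. Consequently, all outcomes of the conditioned experiment in which $X$ is scattered have the same sets $Y_j$, the same numbers of elements of each $A_u$ and $A_v$ in each $Y_j$, and the same $\Phi$.

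For each couple, form $\lfloor f/2\rfloor$ disjoint groups $\{j,j'\}$ of two live indices. Condition further on the number of elements of $A_u$ in each $Y_j\cup Y_{j'}$. This leaves $\Phi$ independent hypergeometric $2\times2$ tables. Each must take a specified value, whose entries $z_1,\dots,z_4$ are at least $\ell$. Let $q_i$ be the probability that the first entry is $z_1+i$. For $1\le i\le\sqrt{\ell/2}$,
\[
\frac{q_iq_{-i}}{q_0^2}=\prod_{k=1}^4\frac{z_k!^2}{(z_k+i)!\,(z_k-i)!}\ge\prod_{k=1}^4\Big(1-\frac{i^2}{z_k}\Big)\ge\frac1{16},
\]
so $q_i+q_{-i}\ge q_0/2$. Summing over $i$ gives $q_0\le3/\sqrt\ell$. By~\eqref{eq:couples}, the required probability is at most $20(30/\sqrt L)^{hr/40}$, which proves the lemma.
\end{proof}

We now fix the constants. First take the absolute constants
\[
r=\lceil30/c\rceil,\qquad\delta=\frac1{16r},\qquad\eps=\Big(\frac{\delta}{4e^2C_0}\Big)^2.
\]
For $\alpha>0$, let $L(\alpha)\ge1/c$ be an integer with $L(\alpha)^{2c\alpha}\ge e^{K+1}$. Put
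\begin{gather*}
L_1=L(\eps),\qquad\gamma=\frac{\eps}{3L_1},\qquad L_2=L(\gamma),\qquad p_0=\frac\gamma{10},\\
R=L_1+3L_1L_2+\lceil4p_0^{-1}\log(1/\eps)\rceil,\qquad t=\lceil2R/\eps\rceil.
\end{gather*}
Finally, let $D$ and $C_1$ be sufficiently large in terms of all these, and assume $b\ge D$. Since $\mu_t(F)\le s\le M$, it suffices to prove
\begin{equation}\label{eq:tail}
\pr(\mu_t(F)\ge m)\le M^{O(1)}e^{-Km}\qquad\text{for }C_1\log M\le m\le s,
\end{equation}
where the implied constant depends only on $K$. Fix such an $m$, and let $\kappa=\min\{a,4\}$. The \emph{dense case} is model (I) or (II) with $p\ge p_0$.

We need two more definitions. An \emph{ear} of $X\subseteq U$ is a trail of length between one and four that starts in $X$, and whose last vertex lies in $X$ or occurs earlier on the trail. A \emph{link} between disjoint $x$-sets $X,X'\subseteq U$ consists of $x$ edge-disjoint paths ending in $X'$, one starting at each vertex of $X$. These paths have length one in model (I) and length two otherwise.

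\begin{lemma}\label{lem:typical}
With probability at least $1-M^{O(1)}e^{-Km}$, the following hold.
\begin{enumerate}
\item[(P1)] If $Z\subseteq U$ and $Y\subseteq W$ satisfy $|Z|\ge\max\{sb^{-10},\eps m/4\}$ and $|Y|\le\eps|W|$, then
\[
e(Z,Y)<\max\{\kappa|Y|,\delta b|Z|\}.
\]
\item[(P2)] In the dense case, $p/2<e(Z,Y)/(|Z||Y|)<3/4$ for all $Z\subseteq U$ and $Y\subseteq W$ with $|Z|\ge m/2$ and $|Y|\ge\eps|W|$.
\item[(P3)] For every $I$ with $|I|\le t$: no set of at least $\eps|W|$ columns is $(2,L_1)$-scattered; no set of at least $\gamma s$ rows is $(2,L_2)$-scattered; and no set of at least $\max\{m,sb^{-10}\}$ rows is $(r,\sqrt b)$-scattered.
\item[(P4)] If $m\le x<sb^{-10}$, then no $x$-set of rows has $4x$ edge-disjoint ears, and no $q\ge1$ disjoint $x$-sets of rows have $6q$ edge-disjoint links among them.
\end{enumerate}
\end{lemma}

\begin{proof}
(P1) Fix $|Z|=z$ and $|Y|=\eta|W|>0$. A violation gives at least $k=\lceil\max\{2|Y|,\delta bz/2\}\rceil$ distinct edges between $Z$ and $Y$. (In model (I) an edge may be counted twice in $e(Z,Y)$, but there $\kappa=4$.) It also forces $k\le a|Y|\le M/8$. By Lemma~\ref{lem:pairs}, a violation with these sizes has probability at most
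\[
\binom sz\binom{|W|}{|Y|}\binom{bz}k(C_0\eta)^k
\le(eb^{10})^z\Big(\frac e\eta\Big)^{k/2}\Big(\frac{2eC_0\eta}\delta\Big)^k
\le(eb^{10})^z2^{-k}\le2^{-\delta bz/4}.
\]
This is at most $e^{-Km}$, and there are at most $M^2$ choices of sizes.

(P2) Compare $F$ with the binomial random graph of edge probability $b/(s-1)$ in model (I), or the binomial bipartite graph of edge probability $p$ in model (II). The required number of edges is the most likely one. Given that number, the required degree sequence is the most likely one. To see this, fix everything except how two vertices on the same side share their private neighbours. The number of possibilities is a binomial coefficient, which does not decrease when their degrees are moved closer together. There are at most $M^2$ edge counts and $M^{2|W|}$ degree sequences. So the binomial graph has the required degrees with probability at least $M^{-3|W|}$.

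In the binomial graph, $e(Z,Y)$ has mean $(p+O(1/m))|Z||Y|$ and is a sum of at most $|Z||Y|$ independent variables in $[0,2]$. By Hoeffding's inequality, (P2) fails for $F$ with probability at most
\[
M^{3|W|}\sum_{z\ge m/2}s^z\,2^{|W|+1}\exp\big(-p_0^2\eps z|W|/32\big).
\]
As $|W|\ge m\ge C_1\log M$, this is at most $e^{-Km}$.

(P3) There are $M^{O(1)}$ sets $I$; fix one and apply Lemma~\ref{lem:scatter}. For the first two assertions, let $\sigma\ge m$ be the size of the side concerned. The union bound gives $2^\sigma e^{-(K+1)\sigma}\le e^{-Km}$. For the third it gives $\sum_{x\ge m}(eb^{10})^xb^{-15x}\le e^{-Km}$.

(P4) Put $\rho=x/s<b^{-10}$. The configurations in question have at most $16s\le M/8$ edges. So Lemma~\ref{lem:pairs} allows a union bound in which each pair has weight $C_0/M$. The possible ears of a fixed $x$-set have total weight at most
\[
\sum_{j=1}^4bx\,(Mb)^{j-1}\,2bx\,(C_0/M)^j\le8C_0^4b^4\rho x\le\sqrt\rho\,x.
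\]
Hence some $x$-set has $4x$ edge-disjoint ears with probability at most
\[
(e/\rho)^x\frac{(\sqrt\rho\,x)^{4x}}{(4x)!}\le(e\rho)^x.
\]
The possible paths of a link from a given vertex to a given $x$-set have total weight at most $C_0^2b^2\rho\le\rho^{3/4}$. Since $q\le1/\rho$ and $x\ge8$, the second assertion fails for given $x$ and $q$ with probability at most
\[
(e/\rho)^{xq}\big(q^2\rho^{3x/4}\big)^{6q}\le(e\rho^2)^{xq}.
\]
Summing over $x\ge m$ and $q\ge1$ completes the proof.
\end{proof}

From now on assume (P1)--(P4). Call a class of columns \emph{big} if it has at least $\eps|W|$ elements. The next two lemmas together imply~\eqref{eq:tail}, and hence Lemma~\ref{lem:heavy}.

\begin{lemma}\label{lem:nobig}
There is a set $I$ with $|I|\le t$ such that $\cP_I$ has no big class.
\end{lemma}

\begin{proof}
We construct $\emptyset=I_0\subseteq\dots\subseteq I_R$, adding at most $2/\eps$ vertices in each round.

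\emph{The dense case.} Let $Y$ be a big class. By (P2), fewer than $m/2$ rows have at most $p|Y|/2$ neighbours in $Y$, and fewer than $m/2$ have at least $3|Y|/4$. Since $s\ge m$, some row does neither. Adding it to $I$ splits $Y$ into classes of size at most $(1-p_0/2)|Y|$. Do this for every big class in every round. After $R$ rounds no big class remains.

\emph{All other cases.} In models (I) and (II) we now have $a<\gamma s/10$ and $b<\gamma|W|/10$. So the second condition in the definition of ``scattered'' holds automatically for the sets in the first two assertions of (P3).

Let $Y$ be a big class. If $a\ge3L_1$, some class $X$ of rows has $d(Y,X)\ge L_1$. Otherwise we could greedily divide the row classes into two groups that each receive at least $L_1$ edges from every vertex of $Y$, contrary to (P3). By (P3) again, $d(Y,X)>a-L_1$. In this case put $Z(Y)=X$. If $a<3L_1$, let $Z(Y)$ be the set of all neighbours of $Y$. In both cases $Z(Y)$ is a union of fewer than $3L_1$ classes, and
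\begin{equation}\label{eq:YZ}
d(Y,Z(Y))>a-L_1,\qquad d(Y,Z(Y))\ge\max\{\kappa,a/2\}.
\end{equation}
Every class $X\subseteq Z(Y)$ has $e(X,Y)\ge a|Y|/(3L_1)\ge\gamma M$. Thus $|X|\ge\gamma s$ and $d(X,Y)\ge\gamma b\ge L_2$, and (P3) gives
\begin{equation}\label{eq:XY}
d(X,Y)>b-L_2\ge b/2.
\end{equation}

Let $F_Y$ be the bipartite multigraph between the rows $Z(Y)$ and the columns $Y$, using disjoint copies of these sets in model (I). To obtain $I_{i+1}$ from $I_i$, consider every big class $Y$ of $\cP_{I_i}$. Add one column from each component of $F_Y$ that has at least $\eps|W|/2$ columns.

Suppose that $\cP_{I_R}$ has a big class $Y_R$. Let $Y_i$ be the class of $\cP_{I_i}$ containing it, let $Z_i=Z(Y_i)$, and fix $y\in Y_R$. Then $Z_0\supseteq\dots\supseteq Z_R$, and every class of $\cP_{I_i}$ in $Z_i$ meets $Z_R$. For $a\ge3L_1$, this holds because each $Z_i$ is a single class receiving more than half of the edges at $y$. For $a<3L_1$, it holds because $Z_i$ is the union of the classes that meet $N(y)$.

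Let $Q$ contain one vertex from each class of $\cP_{I_R}$ in $Z_R$, and consider
\[
\deg(y,Z_i)+\sum_{u\in Q}\deg(u,Y_i).
\]
Each term is nonincreasing in $i$. By~\eqref{eq:YZ} and~\eqref{eq:XY}, the total decrease is less than $L_1+3L_1L_2\le R$. So there is $i<R$ for which no term changes from $i$ to $i+1$. By equitability, every vertex of $F_{Y_{i+1}}$ then has the same degree there as in $F_{Y_i}$. That is, $F_{Y_{i+1}}$ is a union of components of $F_{Y_i}$.

The big class $Y_{i+1}$ contains no vertex of $I_{i+1}$, so each of these components has fewer than $\eps|W|/2$ columns. Some union of them therefore has row set $Z$ and column set $Y$ with $\eps|W|/2\le|Y|\le\eps|W|$. By~\eqref{eq:YZ} and~\eqref{eq:XY},
\[
e(Z,Y)\ge\max\{\kappa|Y|,b|Z|/2\},\qquad b|Z|\ge e(Z,Y)\ge a|Y|/2\ge\eps M/4.
\]
Thus $|Z|\ge\eps s/4$, and this contradicts (P1).
\end{proof}

\begin{lemma}\label{lem:small}
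If $|I|\le t$ and $\cP_I$ has no big class, then every class of rows has fewer than $m$ elements.
\end{lemma}

\begin{proof}
Let $X$ be any largest class of rows, and suppose that $x=|X|\ge m$.

\emph{Case 1:} $x\ge sb^{-10}$. Let $Y$ be a class adjacent to $X$. By adding at most three row classes to $X$, we obtain a set $Z$ with $d(Y,Z)\ge\kappa$ and $x\le|Z|\le4x$. Then (P1) gives $e(Z,Y)<\delta b|Z|$. Hence $d(X,Y)<4\delta b=b/(4r)$.

In models (I) and (II), let $Y^*$ be the set of columns with more than $3x/4$ neighbours in $X$. In model (III), let $Y^*=\emptyset$. We have $|Y^*|\le\eps|W|$: in the dense case by (P2), and otherwise because $|Y^*|\le4b/3=4p|W|/3$ or $Y^*$ is empty. Since $e(X,Y^*)\ge\kappa|Y^*|$, property (P1) gives $d(X,Y^*)<\delta b$.

So the classes outside $Y^*$ together receive more than $b/2$ edges from each vertex of $X$, and each of them receives fewer than $b/(4r)$. Greedily, we can form $r$ disjoint unions of them that each receive at least $b/(4r)\ge\sqrt b$. This contradicts (P3).

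\emph{Case 2:} $x<sb^{-10}$. In model (I), call a class $Y\ne X$ \emph{good} if the edges between $X$ and $Y$ form a perfect matching. In models (II) and (III), require in addition that the edges between $Y$ and some other row class form a perfect matching. We claim that a class $Y$ that is adjacent to $X$ and not good yields at least $e(X,Y)/4$ edge-disjoint ears of $X$.

If $Y=X$, each edge inside $X$ is an ear. If $Y\ne X$ and $d(Y,X)\ge2$, group the edges from each $y\in Y$ to $X$ in twos. This gives at least $e(X,Y)/3$ ears. Otherwise $d(Y,X)=1$ and $|Y|=e(X,Y)\ge x$. In model (I), the maximality of $x$ would then make $Y$ good.

In the bipartite models, since $a\ge2$, there is another class $X'$ adjacent to $Y$. If $d(X',Y)=1$, then $x\ge|X'|=e(X',Y)\ge|Y|\ge x$, and again $Y$ would be good. So $d(X',Y)\ge2$. Take a maximal family of two-edge trails $yuy'$, with $u\in X'$ and $y,y'\in Y$, whose end sets $\{y,y'\}$ are disjoint. We allow $y=y'$. Each vertex of $X'$ has at most one edge to the uncovered part of $Y$. By biregularity at least half of $Y$ is covered, so there are at least $|Y|/4$ trails. Adding the edges from their ends to $X$ turns them into edge-disjoint ears. This proves the claim.

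Ears obtained from different classes $Y$ are edge-disjoint. By (P4), each vertex of $X$ therefore sends fewer than $16$ edges to classes that are not good. So $X$ has at least $b-16$ good classes.

This applies to each of the $q$ row classes of size $x$. In model (I) it gives at least $q(b-16)/2$ edge-disjoint links among them. In the bipartite models, each good class has at least two perfect matchings to these $q$ classes. Grouping those matchings in twos gives at least $q(b-16)/3$ edge-disjoint links. Both conclusions contradict (P4).
\end{proof}

\section{Labelling: proof of Theorem~\ref{thm:types}}\label{sec:algorithm}

A \emph{labelling} of a set $S$ of size $\nu$ is a bijection $\lambda:S\to[\nu]$. A \emph{coset} is a set of labellings $\Lambda=\Gamma\lambda$, where $\Gamma\le\Sym(\nu)$ is called its group. The \emph{width} of $\Lambda$ is
\[
\max_{0\le k\le\nu}\big|\{\lambda^{-1}([k]):\lambda\in\Lambda\}\big|.
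\]
This is also the largest index in $\Gamma$ of the setwise stabiliser of an initial segment $[k]$. Passing to a subcoset does not increase the width.

A \emph{term} over $S$ is an element of $S$, a constant symbol, or a tuple or multiset of terms. A labelling $\lambda$ turns a term $\fx$ into a term $\lambda\fx$ over $[\nu]$. A \emph{placement} of $\fx$ in $\Lambda$ is a nonempty set of the form
\[
\{\lambda\in\Lambda:\lambda\fx=\fx^*\}.
\]
It is a coset, and we call $\fx^*$ its \emph{image}. A rule for choosing placements is \emph{canonical} if the image is unchanged when the elements of $S$ are renamed simultaneously in $\Lambda$ and $\fx$.

The next lemma adapts the object canonisation of Schweitzer and Wiebking~\cite{SW} to the parameter of width. It is proved in Section~\ref{sec:place}.

\begin{lemma}\label{lem:place}
There is an absolute constant $c_0\ge1$ such that a canonical placement of a term of length $\ell$ in a coset of width $w$ can be computed in time $O((\nu+\ell)^{c_0}w^{c_0})$.
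\end{lemma}

Carry out the marking of Section~\ref{sec:structure} with $K=c_0$. Note that $c_0$ is fixed before $D$ and $t$ are chosen.

\begin{lemma}\label{lem:frame}
For every graph $G$ and marked cell $U$, we can compute, in an isomorphism-invariant way, a coset $\Lambda_U$ of labellings of $U$ of width at most $n^{O(1)}2^{\mu_U}$. The time required is $n^{O(1)}2^{c_0\mu_U}$.
\end{lemma}

\begin{proof}
\emph{Heavy cells.} Encode $F$ as a term $\fx$ over $U$. For rule (R1), use the edge set. For (R2) and (R4), use the multiset of columns, each written as the multiset of its neighbours. Every permutation of $U$ that preserves $\fx$ extends to an automorphism of $F$.

Find all tuples $I$ of at most $t$ distinct vertices that attain $\mu_t(F)$. For each, colour refinement orders the classes of $\cP_I$. Let $\Lambda_I$ consist of the labellings of $U$ that map the row classes to consecutive intervals in this order. Its width is at most $2^{\mu_U}$. Place $\fx$ in each $\Lambda_I$ by Lemma~\ref{lem:place}, and let $\Lambda_U$ be the union of the placements with the least image $\fx^*$. This union is invariant under the automorphisms of $F$ that preserve $U$. Hence it is the set of all labellings taking $\fx$ to $\fx^*$, which is a coset. Its width is at most $2^{\mu_U}$ times the number of tuples.

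\emph{Light cells.} Colour $B_U$ by cells. As its degree is bounded, we can compute a canonical form $B^*$ and the coset of all isomorphisms $B_U\to B^*$ in polynomial time~\cite{Luks,BL}. We reorder the vertices of $B^*$ by a deterministic procedure, listing the components one after another.

Let $Q$ be a component, and let $A$ be the stabiliser of a vertex in $\Aut(Q)$. Fixing neighbourhoods one at a time in breadth-first order shows that all composition factors of $A$ have order at most $(2D)!$. This property passes to subgroups and quotients. By the theorem of Babai, Cameron and P\'alfy~\cite{BCP}, a primitive group of degree $q$ with this property has order at most $q^{c_1}$, where $c_1$ depends only on $D$.

Order $V(Q)$ recursively, starting with the group $A$. If the current group is intransitive on the current set, list its orbits in turn and order each using the same group. If it is transitive and the set is not a singleton, choose an invariant partition into $q\ge2$ parts on which it acts primitively. List the parts in turn and order each using the kernel of this action. Along any branch, the product of the numbers $q$ is at most $n$. So the group reached at a vertex $v$ has index at most $n^{c_1}$ in $A$, and it preserves the initial segment of $V(Q)$ ending at $v$.

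An initial segment of $B^*$ consists of some whole components and an initial segment of one more. It therefore has at most $2^{\mu_U}n^{c_1+2}$ images under $\Aut(B^*)$. Each isomorphism $B_U\to B^*$ induces an order on $U$, and these orders form the required coset.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:types}]
Compute the cells, $H$, $S$ and the cosets $\Lambda_U$. Concatenate these cosets in the order of the cells. This gives an invariantly defined coset $\Lambda$ of labellings of $S$. Its width is the largest of their widths, so it is at most $n^{O(1)}2^{\mu(G)}$.

By Theorem~\ref{thm:structure}(a), whose proof does not depend on $K$, the graph $H-S$ is a forest. Root each tree at its central vertex or central edge. Encode a vertex $v$ recursively by a triple: the index of its cell, the set $N_H(v)\cap S$, and the multiset of the codes of its children. Encode a tree by the multiset of the codes of its one or two central vertices. Let $\fx$ be the pair consisting of the edge set of $H[S]$ and the multiset of the codes of the trees. This term has polynomial length. Place it in $\Lambda$ by Lemma~\ref{lem:place}.

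Label $S$ by any member of the placement. Sort the multisets in $\fx^*$, and label the other vertices in the order in which their codes occur. The resulting labelled copy of $G$ is determined by $\fx^*$ and the numbers $|V_i|$ and $d_{ij}$. So the labelling is canonical.

A permutation of $S$ extends to an automorphism of $G$ if and only if it preserves $\Lambda$ and $\fx$. The placement gives generators for the group of these permutations, and we extend them by matching equal codes. The automorphisms fixing $S$ pointwise are those of the forest $H-S$, with each vertex coloured by its cell and its neighbourhood in $S$. They are generated by exchanges of equal members of the multisets in the code. Thus we obtain generators of $\Aut(G)$.

The running time is at most $n^{O(1)}2^{c_0\mu(G)}$. By~\eqref{eq:moment} with $K=c_0$, its expectation on $\G(\tau)$ is $n^{O(1)}$, uniformly in $\tau$.
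\end{proof}

The invariant $\mu$ is computable in polynomial time. To compare $G$ with an arbitrary graph $G'$ on $n$ vertices, first check that $\mu(G')=\mu(G)$, and only then label both. This justifies Remark~(b).

\subsection{Proof of Lemma~\ref{lem:place}}\label{sec:place}

As in~\cite{SW}, we place the parts of an object first and then replace them by their placements. Here ``polynomial'' means polynomial in $\nu$, $\ell$ and $w$, with an absolute exponent.

Besides terms, we place sets $E$ of labellings, and tuples and families of these. The image of $E$ under $\lambda$ is $E\lambda^{-1}$. Each such set will be a union of polynomially many cosets of a known group, and we encode its image by the sorted list of the least elements of the image cosets. Images of terms are encoded by sorting multisets recursively. So images can be compared in polynomial time. If two objects determine each other in a way that commutes with renaming, then a placement of one is a placement of the other.

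\medskip\noindent\emph{Step 1: strings.} Given $f:S\to\{0,1\}$, let $\Lambda_k$ be the set of $\lambda\in\Lambda$ that lexicographically minimise $(f\lambda^{-1}(1),\dots,f\lambda^{-1}(k))$. The members of $\Lambda_k$ with a given value of $\lambda^{-1}([k])$ form a coset, so $\Lambda_k$ is a union of at most $w$ cosets. To obtain $\Lambda_{k+1}$, split these by the value of $\lambda^{-1}(k+1)$, discard the pieces whose next letter is not minimal, and merge the pieces with the same $\lambda^{-1}([k+1])$. Generators for a merged coset are given by the generators of its pieces and the quotients of their representatives. Finally, $\Lambda_\nu$ is a canonical placement of $f$. In particular, we can place an element of $S$.

\medskip\noindent\emph{Step 2: pairs.} Let $P$ and $Q$ be canonical placements of $\fx$ and $\fy$. Regard $P\times Q$ as a coset of labellings of $S\times S$ by $[\nu]^2$, ordered lexicographically. Its width is at most $\nu w^2$. Apply Step~1 to the indicator of the diagonal. The result is the set of $(\alpha,\beta)\in P\times Q$ with $\alpha\beta^{-1}=\sigma$, for a canonically chosen $\sigma\in\Gamma$. Its first coordinates are exactly the $\alpha\in\Lambda$ with $\alpha\fx=\fx^*$ and $\alpha\fy=\sigma\fy^*$. This places $(\fx,\fy)$. By iteration we can place tuples.

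\medskip\noindent\emph{Step 3: forgetting a choice.} Let $\mathcal Y$ be a nonempty set of polynomial size, defined invariantly from $\Lambda$ and $\fx$. Suppose that we have canonical placements of $(\fx,\fy)$ for all $\fy\in\mathcal Y$. Keep those in which the image of $\fx$ is least, say $\fx^*$. We claim that their union is a canonical placement of $\fx$. Let $\lambda$ lie in a kept placement, that of $(\fx,\fy)$, and let $\lambda'\in\Lambda$ satisfy $\lambda'\fx=\fx^*$. Then $g=\lambda'^{-1}\lambda$ preserves $\Lambda$ and $\fx$. So $\lambda'$ lies in the placement of $(\fx,g\fy)$, which is also kept.

\medskip\noindent\emph{Step 4: families indexed by $S$.} Suppose that objects $\fx_v$, for $v\in S$, have been placed by a common canonical rule. Call $X\subseteq S$ \emph{admissible} if $X=\lambda^{-1}([k])$ for some $\lambda\in\Lambda$ and some $k$. There are at most $(\nu+1)w$ admissible sets. We place $\fx_X=\{(v,\fx_v):v\in X\}$ for each of them, in order of size. The empty set has placement $\Lambda$. If $X\ne\emptyset$, there is at least one $v\in X$ with $X\setminus\{v\}$ admissible. For each such $v$, Step~2 places $(\fx_{X\setminus\{v\}},v,\fx_v)$, and hence $(\fx_X,v)$. Forget $v$ by Step~3. In the end we have placed the whole family $\fx_S$.

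\medskip\noindent\emph{Step 5: sets of cosets.} Let $J$ be a nonempty set of at most $\ell$ subcosets of $\Lambda$, all with the same group $\Delta$. Given $\Delta$, the set $J$ and its union $\Omega$ determine each other, so we place $\Omega$.

Let $\Delta_k$ be the setwise stabiliser of $[k]$ in $\Delta$. Call $\lambda,\lambda'\in\Omega$ \emph{$k$-equivalent} if $\lambda'\lambda^{-1}$ agrees on $[k]$ with an element of $\Delta_k$. We call the equivalence classes \emph{$k$-bundles}. Each is a union of cosets of $\Delta_k$, and $\Omega$ contains at most $\ell w$ such cosets. So all bundles can be listed in polynomial time. The only $0$-bundle is $\Omega$. The $\nu$-bundles are the members of $J$, and each is a canonical placement of itself, with image $\Delta$. We place all bundles by downward induction on $k$.

Let $E$ be a $k$-bundle with $k<\nu$. The group $\Theta=\Delta_k\cap\Delta_{k+1}$ has index at most $\nu$ in $\Delta_k$. Split $E$ into at most $\nu$ parts, by requiring $\lambda'\lambda^{-1}$ to agree on $[k]$ with an element of $\Theta$. Since $\Delta\Omega=\Omega$, each part $E'$ satisfies $\Delta_kE'=E$. For $v\in S$, put
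\[
E'_v=\{\lambda\in E':\lambda(v)=k+1\},\qquad\widehat E_v=\Delta_{k+1}E'_v.
\]
If $E'_v$ is nonempty, then $\widehat E_v$ is a $(k+1)$-bundle. Indeed, any two members of $E'_v$ are $(k+1)$-equivalent. Conversely, if $\lambda\in E'_v$, $\lambda'\in\Omega$, and $\lambda'\lambda^{-1}$ agrees on $[k+1]$ with $g\in\Delta_{k+1}$, then $g^{-1}\lambda'\in E'_v$.

The stabiliser of $k+1$ in $\Delta_{k+1}$ is $\Theta$, so $E'_v=\{\lambda\in\widehat E_v:\lambda(v)=k+1\}$. Thus $E'$ and the family $(\widehat E_v)_{v\in S}$ determine each other, and Step~4 places $E'$. As $E'$ determines $E$, this is a placement of $(E,E')$. Forget $E'$ by Step~3. The resulting placement of $E$ depends only on $\Lambda$, $E$, $k$ and $\Delta$, and is canonical. Each bundle is treated once, so the total time is polynomial.

\medskip\noindent\emph{Step 6: terms.} Work upwards through the term. Constants and the empty multiset have placement $\Lambda$. Elements and tuples are handled by Steps~1 and~2. For a nonempty multiset, group its distinct members by their image and multiplicity. Within a group, all placements have the same permutation group, and each member is determined by its placement and the common image. So Step~5 places the set of these members. Combine the groups by Step~2, in the order of their images and multiplicities. This places the multiset and completes the proof.\qed

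\section*{Appendix}

We verify Example~\ref{ex:WL}. The construction of Cai, F\"urer and Immerman~\cite{CFI}, in its standard uncoloured form, gives for each $k$ two non-isomorphic graphs with $O(k)$ vertices and edges, and no isolated vertices, that agree on all sentences of counting logic with $2k$ variables. Let $B_0$ and $B_1$ be their vertex--edge incidence graphs, with the two sides distinguished. These are non-isomorphic, and they agree on all such sentences with $k$ variables.

Take $q$ disjoint copies of $B_0$, with vertex sides $X_1,\dots,X_q$ and edge sides $Y_1,\dots,Y_q$. Make $\bigcup_iX_i$ a clique, and join $X_i$ completely to $Y_j$ whenever $j<i$. Let $\bfd$ be the resulting degree sequence. The $2q$ sets $X_i,Y_i$ occupy disjoint ranges of degrees.

Give the vertices of $X_i$ weight $\omega=i$ and those of $Y_i$ weight $\omega=-i$. The sum $\sum_{uv\in E}(\omega(u)+\omega(v))$ depends only on $\bfd$. Our graph contains every pair of positive total weight and no pair of negative total weight, so the same is true of every graph with degree sequence $\bfd$. The pairs of weight zero are those between $X_i$ and $Y_i$. Hence in $\G(\bfd)$ the $q$ bipartite graphs on $(X_i,Y_i)$ are independent, and each is uniform among the $k^{O(k)}$ graphs with the degrees of $B_0$.

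Take $q=k^{Ck}$ for a large constant $C$. Then a.a.s.\ one of these bipartite graphs is a copy of $B_0$. Replace it by $B_1$. The new graph is not isomorphic to the old one, since an isomorphism would preserve each $X_i$ and $Y_i$. However, Duplicator wins the $k$-pebble counting game on the two graphs, by using her strategy for $B_0,B_1$ on the altered part and the identity elsewhere. By~\cite{CFI}, the Weisfeiler--Leman algorithm of dimension $k-1$ does not distinguish them. Finally, $\log n=O(k\log k)$ gives $k=\Omega(\log n/\log\log n)$.\qed

\end{document}
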